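\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\CT}{CT}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The inverse resonance problem for planar obstacles]{Determinants and the
Inverse Resonance Problem for Planar Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic smooth simply connected obstacle in the plane is determined
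up to congruence, among all smooth obstacles, by the resonances of its exterior
Dirichlet Laplacian. The same holds for almost every real-analytic obstacle and for
every ellipse. No symmetry, convexity or trapping is assumed. The proof uses a
determinant in two variables, which is shown to depend only on the resonances. Its
asymptotics yield the minors of the Grunsky matrix of the exterior Riemann map, and
from these the map is recovered.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Laplacian outside a bounded obstacle has no eigenvalues, and the place of the
discrete spectrum is taken by the resonances. The exterior form of Kac's question asks
whether the resonances determine the obstacle. Our purpose is to show that, in the
plane, they do so generically.

By an \textit{obstacle} we mean the closure $\cO$ of a nonempty bounded open subset of
$\bbC$ with smooth boundary $\Gamma$, such that $\bbC\setminus\cO$ is connected. Let
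$\Delta\ge0$ be the Dirichlet Laplacian on $\bbC\setminus\cO$. The cut-off resolvent
$(\Delta-\lambda^2)^{-1}$ continues meromorphically from $\im\lambda>0$ to the
logarithmic cover $\Lambda$ of $\bbC\setminus\{0\}$. Its poles in $\Lambda$ are the
\textit{resonances}, and two obstacles are \textit{isopolar} if they have the same
resonances with the same multiplicities.

Few obstacles have been known to be determined by these data. Hassell-Zworski
\cite{HZw} treated the ball in three dimensions, and Christiansen \cite{C1} treated
balls in odd dimensions with the Neumann condition. In the plane, Zelditch \cite{Ze}
obtained uniqueness within a class of analytic obstacles made of two mirror-image
components. These results rest on heat invariants or on the wave invariants of a trapped
ray, and a single convex obstacle traps no rays. Other results start from different
data. Hassell-Zelditch \cite{HZe} proved that simply connected planar obstacles with a
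given scattering phase form a compact set, and Zworski \cite{Zw} proved uniqueness when
the polar part of the scattering matrix at a resonance is given.

A connected obstacle is described by its exterior Riemann map,
\begin{equation}\label{eq.psi}
\psi(w)=c_0+cw\Bigl(1+\sum_{m\ge2}x_mw^{-m}\Bigr),\qquad |w|\ge1,
\end{equation}
where $c>0$ is the capacity. We give the set $\cX$ of connected obstacles the $C^\infty$
topology of $\psi|_{S^1}$. It is an open subset of a Fr\'echet space, and hence a Baire
space. Our main results are the following.

\begin{theorem}\label{thm.generic}
For $\cO$ in a residual subset of $\cX$, every obstacle isopolar to $\cO$ is congruent
to $\cO$.
\end{theorem}

\begin{theorem}\label{thm.analytic}
Let $\cO\in\cX$ have real-analytic boundary. Suppose that for some $m_0$ the numbers
$\re x_m$, $\im x_m$, $m\ge m_0$, are algebraically independent over $\bbQ$. Then every
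obstacle isopolar to $\cO$ is congruent to $\cO$.
\end{theorem}

The hypothesis of Theorem \ref{thm.analytic} places no condition on any finite set of
coefficients. The algebraic independence holds almost surely whenever the $x_m$ are
chosen independently from absolutely continuous distributions, for instance uniformly in
the discs $|x_m|\le4^{-m}$.

Our use of a determinant follows the work of Borthwick-Judge-Perry \cite{BJP} on isopolar
surfaces of infinite area. They construct a determinant which vanishes at the
resonances but is not a priori a resonance invariant, and they control it by factoring
it over its zeros. They then compare asymptotic expansions to obtain invariants,
expressed through a conformal uniformization. Here the determinant $D(\eps,t)$ is that
of the single layer operator, with $\lambda^2$ and $\log\lambda$ treated as independent
variables. Its factorization gives:

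\begin{theorem}\label{thm.shifts}
The scattering matrices of isopolar obstacles have the same eigenvalues at every
frequency. In particular, isopolar obstacles have the same scattering phase and the same
number of components.
\end{theorem}

To state what the asymptotics give, define the Grunsky coefficients $b_{kn}$ by
\begin{equation}\label{eq.grunsky}
\log\frac{\psi(w)-\psi(\omega)}{c(w-\omega)}=-\sum_{k,n\ge1}b_{kn}w^{-k}\omega^{-n}.
\end{equation}
Let $C$ be the symmetric matrix with entries $C_{kn}=\sqrt{kn}\,b_{kn}$, let
$C_{k\times n}$ be its upper left $k\times n$ corner, and put
\[
\tau(k,n)=\det\bigl(I-C_{k\times n}C_{k\times n}^*\bigr)
=\det\begin{pmatrix}I&C_{k\times n}\\ C_{k\times n}^*&I\end{pmatrix},
\qquad \tau(0,n)=\tau(k,0)=1 .
\]

\begin{theorem}\label{thm.tau}
Let $\cO\in\cX$ have real-analytic boundary. Every obstacle isopolar to $\cO$ is
connected and has real-analytic boundary, the same capacity, and the same $\tau(k,n)$
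for all $k$ and $n$.
\end{theorem}

Since $\tau(1,n)=1-\sum_{i\le n}i|x_{i+1}|^2$, all the moduli $|x_m|$ are determined.
For an ellipse only $x_2$ can be nonzero, so we obtain:

\begin{corollary}
Every ellipse is determined up to congruence, among all obstacles, by its resonances.
\end{corollary}

Theorem \ref{thm.tau} is proved in three steps. We first expand the coefficient of
$t^{2j+1}$ in $D(\eps,t)$ as $j\to\infty$. Next we show that, for an analytic boundary,
this expansion determines a continuation in $j$, meromorphic at each order in $\eps$.
Finally we find the numbers $\tau(k,n)$ in the singularity of this continuation at
$j=n$.

\medskip\noindent\textbf{Remarks.}
\begin{enumerate}
\item We do not know whether \emph{every} obstacle is determined by its resonances. Our
proofs use resonances on infinitely many sheets of $\Lambda$, and they say nothing about
odd dimensions.
\item By Theorem \ref{thm.shifts}, the compactness theorem of \cite{HZe} applies to
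isopolar classes in $\cX$. For results of a related kind on potentials in even
dimensions, see Christiansen \cite{C2}.
\item Several of our tools have a history. The link between resonances on distant sheets
and eigenvalues of the scattering matrix is studied in \cite{CH}. Faber polynomials and
Grunsky coefficients were used in static inverse problems by Choi-Kim-Lim \cite{CKL}, and
truncated Grunsky determinants appear in Johansson-Viklund \cite{JV}. The matrix $T$ of
\S\ref{sec.model} is a version of Waterman's transition matrix \cite{Wa}, continued to
complex angular momentum in the manner of Regge \cite{Re}.
\end{enumerate}

The determinant is introduced in \S\ref{sec.det} and factored in \S\ref{sec.factor},
where Theorem \ref{thm.shifts} is proved. Its asymptotics are described in
\S\ref{sec.asymp}, and Theorem \ref{thm.tau} is proved in \S\ref{sec.poles}. The two
uniqueness theorems follow in \S\ref{sec.unique}. Appendix \ref{app.gram} contains the
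proof of the expansion used in \S\ref{sec.asymp}. Throughout, a prime marks an object
attached to a second obstacle $\cO'$ and never denotes a derivative.

\section{A determinant in two variables}\label{sec.det}

We use $s=2\log(\lambda/2)-i\pi$ as a global coordinate on $\Lambda$ and set
$\eps=e^s=-\lambda^2/4$. Let $J(\eps),V(\eps):H^{-1/2}(\Gamma)\to H^{1/2}(\Gamma)$ be the
operators with the respective kernels
\[
\sum_{p\ge0}\frac{\eps^p|z-\zeta|^{2p}}{p!^2},\qquad
\sum_{p\ge0}\frac{\eps^p|z-\zeta|^{2p}}{p!^2}
\Bigl(\beta+\sum_{i=1}^p\frac2i-\log|z-\zeta|^2\Bigr).
\]
Both are entire in $\eps$. The constant $\beta$ is taken so large that $V(0)$ is positive
definite and invertible \cite[Ch.~8]{Mc}. When two obstacles are compared we use the same
$\beta$ for both. By the series for the Bessel function $K_0$, the single layer operator
of the free resolvent $R_0(\lambda)$ is
\[
\mathcal S(\lambda)=\frac1{4\pi}\bigl(V(\eps)+t_sJ(\eps)\bigr),\qquad t_s=-s-2\gamma-\beta,
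\]
where $\gamma$ is Euler's constant.

For $l\ge0$ let
\[
e_l(z)=\sum_{p\ge0}\frac{l!\,\eps^pz^{l+p}\bar z^p}{p!\,(l+p)!},\qquad
d_l=d_{-l}=\frac{(-\eps)^l}{l!^2},
\]
and obtain $e_{-l}$ by exchanging $z$ and $\bar z$. By Graf's addition theorem the kernel
of $J$ is $\sum_{l\in\bbZ}d_le_l(z)e_{-l}(\zeta)$, so $J$ is of trace class. We define
\[
D(\eps,t)=\det\bigl(I+tV(\eps)^{-1}J(\eps)\bigr)=\sum_{K\ge0}E_K(\eps)t^K .
\]
This function is holomorphic for $\eps$ near $0$ and $t\in\bbC$. By the analytic Fredholm
theorem it is meromorphic on $\bbC^2$.

\begin{lemma}\label{lem.res}
If $|\lambda|$ is sufficiently small, then $\lambda\in\Lambda$ is a resonance if and only
if $D(e^s,t_s)=0$.
\end{lemma}

\begin{proof}
We may assume that $V(\eps)$ is invertible and that $|\lambda|^2$ lies below the
Dirichlet spectrum of the interior. Then $D(e^s,t_s)\neq0$ means that
$\mathcal S(\lambda)$, which is Fredholm of index zero, is invertible. We use two
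standard identities, which extend from $\im\lambda>0$ to $\Lambda$. First, the direct sum
of the interior and exterior resolvents is $R_0-R_0r^*\mathcal S^{-1}rR_0$, where $r$ is
restriction to $\Gamma$. So there is no resonance where $\mathcal S$ is invertible.
Second, the sum of the interior and exterior Dirichlet-to-Neumann maps is an inverse of
$\mathcal S$ on smooth functions. These maps are expressed through the cut-off
resolvents, so they are holomorphic where there is no resonance.
\end{proof}

Let $G_{lm}=\int_\Gamma e_{-l}V^{-1}e_m$. For a finite set $S\subset\bbZ$ write
$d_S=\prod_{l\in S}d_l$, and let $G_S$ be the principal submatrix indexed by $S$. The same
notation will be used for other sequences and matrices. The Cauchy-Binet formula gives
\begin{equation}\label{eq.CB}
E_K=\sum_{|S|=K}d_S\det G_S .
\end{equation}
At $\eps=0$ each $G_S$ is positive definite, because harmonic polynomials are determined
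by their values on $\Gamma$. The terms of lowest order in \eqref{eq.CB} therefore have a
common sign, and
\begin{equation}\label{eq.order}
\operatorname{ord}_{\eps=0}E_K=\min_{|S|=K}\sum_{l\in S}|l|=\lfloor K^2/4\rfloor .
\end{equation}

Finally, let $S(\lambda)$ be the scattering matrix. Writing the scattered wave as a
single layer potential (see \cite{EP}), one finds that $S(\lambda)-I$ has the same
nonzero eigenvalues as $-2\pi i(V+t_sJ)^{-1}J$. Thus
\begin{equation}\label{eq.S}
\det\bigl(I+u(S(\lambda)-I)\bigr)=\frac{D(e^s,t_s-2\pi iu)}{D(e^s,t_s)},\qquad u\in\bbC .
\end{equation}

\section{Factorization of the determinant}\label{sec.factor}

The resonances are the zeros of $D$ on a single transcendental curve. In this section we
show that they nevertheless fix $D$ on all of $\bbC^2$.

\begin{lemma}\label{lem.factor}
As a formal power series in $\eps$, we have $D=\prod_{j\ge0}W_j$. Here $W_0=1-t/t_0(\eps)$
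with $t_0$ holomorphic and nonzero near $0$. For $j\ge1$, $W_j$ is a quadratic polynomial
in $t$ with constant term $1$. Its roots have the form $\eta^{-2j}u(\eta)$, where
$\eps=\eta^2$ and $u$ is holomorphic and nonzero near $0$.
\end{lemma}

\begin{proof}
By \eqref{eq.order}, $D$ is an entire function of $t$ over the complete field
$\bbC((\eps))$. Its Newton polygon has a side of slope $0$ and length $1$, and a side of
slope $j$ and length $2$ for each $j\ge1$. The non-archimedean Weierstrass theorem
\cite[Ch.~IV]{Ko} gives the product, with one factor for each side.

For $j\ge1$ put $D_j(\eps,u)=\eps^{j^2}D(\eps,\eps^{-j}u)$. By \eqref{eq.order} and the
maximum principle this is holomorphic across $\eps=0$, and $D_j(0,u)$ is $u^{2j-1}$ times
a quadratic with nonzero roots. The Weierstrass preparation theorem shows that the two
roots of $W_j$ converge and have the stated form. For $j=0$ use the implicit function
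theorem.
\end{proof}

\begin{lemma}\label{lem.rouche}
Let $f(\eta)$ have a pole at $\eta_0$, and let $\eps(\eta)$ be holomorphic and
nonconstant near $\eta_0$. Then there are points $\eta_m\to\eta_0$, $\eta_m\ne\eta_0$,
and logarithms $s_m$ of $\eps(\eta_m)$ such that $f(\eta_m)=t_{s_m}$.
\end{lemma}

\begin{proof}
On a half-plane $\im t<-R$, the function $f$ has a holomorphic inverse branch $\eta(t)$
tending to $\eta_0$ at infinity. A branch $\sigma(t)$ of $\log\eps(\eta(t))$ is
$O(\log|t|)$ there. For large $m$, Rouch\'e's theorem gives a solution of
$t+2\pi im+\sigma(t)+2\gamma+\beta=0$ in the disc $|t+2\pi im|<m$. Take $\eta_m=\eta(t)$
and $s_m=\sigma(t)+2\pi im$.
\end{proof}

\begin{proposition}\label{prop.D}
If $\cO$ and $\cO'$ are isopolar, then $D=D'$.
\end{proposition}

\begin{proof}
Let $j\ge1$ and let $f=\eta^{-2j}u(\eta)$ be a root of $W_j$. Apply Lemma
\ref{lem.rouche} with $\eta_0=0$ and $\eps=\eta^2$. By Lemma \ref{lem.res} the points
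$s_m$ are resonances of $\cO$, hence of $\cO'$. So the holomorphic function
$D_j'(\eta^2,u(\eta))$ vanishes at the $\eta_m$, and therefore identically. Thus $f$ is a
root of $W_j'$. By symmetry the quadratics $W_j$ and $W_j'$ have the same set of roots,
so they are equal.

It remains to show that $t_0=t_0'$. Suppose not. For small $\eps$,
\[
F:=\frac{D}{D'}=\frac{t_0'}{t_0}\cdot\frac{t-t_0}{t-t_0'} .
\]
The formula $t_0'=t+2\partial_tF/\partial_t^2F$ continues $t_0'$ meromorphically to
$\bbC$, and $t_0$ is continued in the same way. Put
\[
\varphi(s)=\frac{t_s-t_0(e^s)}{t_s-t_0'(e^s)},\qquad \varphi_m(s)=\varphi(s+2\pi im).
\]
By \eqref{eq.S}, $\det S/\det S'=\varphi_1/\varphi_0$. By \cite[Theorem 4.5]{CH}, the
order of $\det S$ at $\lambda\in\Lambda$ is the multiplicity of $\bar\lambda$ as a
resonance minus that of $\lambda$. Hence $\varphi_1/\varphi_0$ has no zeros or poles, and
the divisor of $\varphi$ is $2\pi i$-periodic.

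If $\eps\ne0$ is not a pole of $t_0$ or $t_0'$, then $\varphi$ is finite and nonzero at
all but at most two of the logarithms of $\eps$. By periodicity it is so at all of them.
Thus, away from these poles, $t_s=t_0(e^s)$ implies $t_0(e^s)=t_0'(e^s)$. If $t_0$ had a
pole, Lemma \ref{lem.rouche} would produce zeros of $t_0-t_0'$ accumulating there, which
is impossible. The same applies to $t_0'$. So $\varphi$ is entire and has no zeros.

The functions $1/(\varphi_m-1)=(t_s-2\pi im-t_0')/(t_0'-t_0)$ are in arithmetic
progression, which gives
\[
\varphi_0\varphi_1+\varphi_1\varphi_2-2\varphi_0\varphi_2+\varphi_0+\varphi_2-2\varphi_1=0 .
\]
Borel's theorem \cite[Ch.~VII]{La} says that zero-free entire functions, no two of which
are proportional, are linearly independent. So two of the six functions $\varphi_m$,
$\varphi_m\varphi_n$ above are proportional. As $s\to-\infty$ along the real axis, the
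three numbers $\varphi_m-1$ are distinct and nonzero, tend to $0$, and have ratios
tending to $1$. So the six functions are distinct and all tend to $1$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.shifts}]
The first assertion follows from Proposition \ref{prop.D} and \eqref{eq.S}. The
scattering phase is the continuous argument of $\det S(\lambda)$ which tends to $0$ with
$\lambda$ \cite{CD,HZe}, so it is determined. By the Birman-Krein formula it determines
the relative heat trace. The constant term in the small-time expansion of that trace is a
nonzero universal multiple of the total curvature of $\Gamma$ \cite[\S1]{HZe}, hence of
the number of components.
\end{proof}

\section{Asymptotics of the determinant}\label{sec.asymp}

\subsection{Uniformization}

From now on $\cO$ is connected, and we translate it so that $0$ is an interior point. We
identify $\Gamma$ with the unit circle by means of $\psi$, and let $V$ act on densities
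with respect to $d\theta/2\pi$.

The function \eqref{eq.grunsky} is smooth on the torus, so the $b_{kn}$ decrease rapidly.
Also $\|C\|<1$ \cite[\S9.4]{Po}. Hence all $\tau(k,n)$ are positive, and $\tau(j,j)$ has a
positive limit. The Faber polynomials \cite[Ch.~3]{Po} are given by $F_0=1$ and
\begin{equation}\label{eq.faber}
F_l(\psi(w))=w^l+l\sum_{n\ge1}b_{ln}w^{-n},\qquad l\ge1 .
\end{equation}
Set $F_{-l}=\bar F_l$. Since $-\log|w-\omega|^2=\sum_{l\ne0}w^l\omega^{-l}/|l|$,
equation \eqref{eq.grunsky} gives $V(0)w^l=F_l/|l|$ for $l\ne0$, while $V(0)1$ is
constant. So in the Faber basis $G(0)$ has diagonal entries $|l|$ for $l\ne0$. Its only
off-diagonal entries are $knb_{kn}$, in position $(-k,n)$, and their conjugates. As
$z^l=c^lF_l+{}$(lower terms), \eqref{eq.CB} yields
\begin{equation}\label{eq.lead}
\frac{E_{2j+1}}{(jd_j)^2E_{2j-1}}=c^{4j}\frac{\tau(j,j)}{\tau(j-1,j-1)}+O(\eps).
\end{equation}
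Letting $j\to\infty$ we recover $c$. This proves:

\begin{lemma}\label{lem.diag}
Isopolar connected obstacles have the same capacity and the same $\tau(j,j)$ for all $j$.
\end{lemma}

After a dilation we assume that $c=1$.

\subsection{The model series}\label{sec.model}

In this subsection and in Proposition \ref{prop.pole}, $\psi=\sum_{n\le1}c_nw^n$ may be
any series with $c_1=1$ and rapidly decreasing coefficients. Univalence is not needed,
since \eqref{eq.grunsky} and \eqref{eq.faber} make sense formally. Put
$\psi^*=\sum\bar c_nw^{-n}$.

We use matrices in the basis $w^l$, $l\in\bbZ$. Let $Z$ and $Z^*$ be multiplication by
$\psi$ and $\psi^*$. Let $N=w\partial_w$, and let $N_\nu=N+\nu$ for
$\nu\in\bbC\setminus\bbZ$. Set $X=N_\nu^{-1}[N,Z]$ and $Y=N_\nu^{-1}[N,Z^*]$. Since
multiplication operators commute, induction gives
\begin{equation}\label{eq.ad}
\ad_Z^p(N_\nu^{-1})=p!\,X^pN_\nu^{-1},\qquad \ad_{Z^*}^p(N_\nu^{-1})=p!\,Y^pN_\nu^{-1},
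\end{equation}
where $\ad_Z=[Z,\cdot\,]$. Define formal power series in $\eps$ by
\[
A=\sum_{p\ge0}\frac{\eps^p}{p!}Z^{*p}X^p,\qquad B=\sum_{p\ge0}\frac{\eps^p}{p!}Z^pY^p .
\]
Let $U_{lm}$ and $\tilde U_{lm}$ be the coefficients of $w^{l-m}$ in the formal series
$(\psi/w)^{\nu+m}$ and $(w\psi^*)^{-\nu-m}$. They are polynomials in $\nu$. The matrix $U$
is upper triangular, $\tilde U$ is lower triangular, and both have unit diagonal. Define
weights by
\[
\kappa_0=1,\qquad \frac{\kappa_l}{\kappa_{l-1}}=\frac{-\eps}{(\nu+l)(\nu+l-1)},
\]
so that $(j+l)d_{j+l}=jd_j\kappa_l$ when $\nu=j>|l|$.

Let a subscript $L$ denote the principal submatrix indexed by $[-L,L]$, and set
\[
T=(B_L\tilde U_L)^{-1}A_LU_L,\qquad
\Theta^L_n=\sum_{S}\frac{\kappa_S}{\kappa_{[-L,n]}}\det T_S=1+O(\eps).
\]
The sum is over the sets $S\subset[-L,L]$ with $L+n+1$ elements.

Let $\cR$ be the space of meromorphic functions of the form
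\[
f(\nu)=(\text{polynomial})+\sum_{n\in\bbZ}\sum_{i=1}^{r}\frac{a_{n,i}}{(\nu-n)^i},
\]
with $r$ finite and $a_{n,i}$ rapidly decreasing in $n$. Let $\cR_{\exp}$ be the subspace
in which the decrease is exponential. By partial fractions, both are algebras. Termwise
expansion in powers of $1/\nu$ defines a homomorphism $f\mapsto\hat f$ from $\cR$ to
formal Laurent series, which commutes with integer shifts of $\nu$.

\begin{lemma}\label{lem.borel}
If $f\in\cR_{\exp}$ and $\hat f=0$, then $f=0$.
\end{lemma}

\begin{proof}
The polynomial part vanishes. The function $\sum a_{n,i}y^{i-1}e^{ny}/(i-1)!$ is
holomorphic in a strip about the imaginary axis. Its derivatives at $0$ are the
coefficients of $\hat f$, so it is zero. On the imaginary axis it is a polynomial in $y$
with periodic coefficients, and so each coefficient vanishes.
\end{proof}

\begin{lemma}\label{lem.rho}
There is a formal series $\rho(\nu)=1+\sum_{p\ge1}\eps^p\rho_p(\nu)$, with
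$\rho_p\in\cR$, such that for each $n$
\[
\Theta_n^L/\Theta_{n-1}^L=\rho(\nu+n)+O(L^{-\infty})
\]
at each order in $\eps$, locally uniformly in $\nu\notin\bbZ$. The coefficients of
$\hat\rho_p$ are continuous in $\psi\in C^\infty(S^1)$. If the $c_n$ decrease
exponentially, then $\rho_p\in\cR_{\exp}$. Moreover,
\begin{equation}\label{eq.rho1}
\rho_1(\nu)=\frac{2(\nu^2+1)}{\nu(\nu^2-1)}-\sum_{n\ge1}\frac{2\nu n|x_{n+1}|^2}{\nu^2-n^2}.
\end{equation}
\end{lemma}

\begin{proof}
We work modulo $\eps^{P+1}$. The order of $\kappa_S/\kappa_{[-L,n]}$ in $\eps$ is
$\sum_Sl-\sum_{[-L,n]}l$. So only sets agreeing with $[-L,n]$ outside $[n-P,n+P]$
contribute to $\Theta_n^L$. Fix an interval $\Omega\supset[n-P-1,n+P]$, and let
$\Omega_-$ be the part of $[-L,L]$ to its left. Put $M=B_L^{-1}A_L$ and form the Schur
complement
\[
M^\sharp=M_{\Omega}-M_{\Omega,\Omega_-}(M_{\Omega_-})^{-1}M_{\Omega_-,\Omega}.
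\]
Since $U$ and $\tilde U$ are triangular, for $S\subset\Omega$ we have
\begin{equation}\label{eq.schur}
\det T_{\Omega_-\cup S}=\det M_{\Omega_-}\cdot
\det\bigl(\tilde U_\Omega^{-1}M^\sharp U_\Omega\bigr)_S .
\end{equation}
The first factor cancels in $\Theta^L_n/\Theta^L_{n-1}$.

Because $M=I+O(\eps)$, each coefficient of $M^\sharp$ is a finite sum of words in $Z$,
$Z^*$, $[N,Z]$, $[N,Z^*]$, $N_\nu^{-1}$ and the projections onto $[-L,L]$ and $\Omega_-$.
An entry of such a word is a sum over paths in $\bbZ$, with a fixed number of steps and
with endpoints in $\Omega$. Each step has a weight which decreases rapidly with its
length, and certain sites $a$ along the path contribute factors $(\nu+a)^{-1}$. The paths
reaching a distance $L$ have total weight $O(L^{-\infty})$, and exponentially small total
weight if the $c_n$ decrease exponentially. This gives the limit as $L\to\infty$. The
partial fraction coefficients of $\prod(\nu+a_i)^{-1}$ are bounded uniformly in the
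integers $a_i$, so the limit lies in $\cR$, or in $\cR_{\exp}$. Continuity in $\psi$
follows by dominated convergence. Once $L=\infty$, shifting all indices by $n$ has the
same effect as replacing $\nu$ by $\nu+n$.

To first order, the ratio $\det T_{[-L,0]}/\det T_{[-L,-1]}$ contributes
\[
(Z^*X-ZY)_{00}=\sum_{n\le1}n|c_n|^2\Bigl(\frac1{\nu+n}+\frac1{\nu-n}\Bigr)
\]
to $\rho_1$. The only other term of $\Theta_0^L$ at this order comes from
$S=[-L,-1]\cup\{1\}$, and its coefficient is $-1/(\nu(\nu+1))-|c_0|^2$. Subtracting the
corresponding term of $\Theta^L_{-1}$ gives \eqref{eq.rho1}.
\end{proof}

\subsection{Asymptotic invariants}

The connection between the model and the determinant is given by the next lemma, whose
proof is in Appendix \ref{app.gram}. Put
\[
\Xi(\nu)=1+2\sum_{q\ge1}\prod_{a=1}^q\frac{\kappa_a\,\rho(\nu+a)}{\kappa_{1-a}\,\rho(\nu+1-a)} .
\]
The $q$th term has order $q^2$ in $\eps$.

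\begin{lemma}\label{lem.link}
As $j\to\infty$, each Taylor coefficient in $\eps$ of $(jd_j)^{-2}E_{2j+1}/E_{2j-1}$ has
an asymptotic expansion in powers of $1/j$. It is $\hat f(j)$, where $f\in\cR$ is the
corresponding coefficient of $\rho(\nu)^2\,\Xi(\nu)/\Xi(\nu-1)$.
\end{lemma}

\begin{proposition}\label{prop.inv}
Isopolar connected obstacles of capacity one have the same $\hat\rho_p$ for all $p$. In
particular, they have the same moments
\begin{equation}\label{eq.moments}
\sum_{n\ge1}n^{2q+1}|x_{n+1}|^2,\qquad q=0,1,2,\dots
\end{equation}
\end{proposition}

\begin{proof}
The coefficient of $\eps^p$ in $\rho(\nu)^2\Xi(\nu)/\Xi(\nu-1)$ is $2\rho_p$ plus a
universal expression in shifts of $\rho_1,\dots,\rho_{p-1}$. The first claim follows by
induction from Proposition \ref{prop.D} and Lemma \ref{lem.link}. By \eqref{eq.rho1}, the
moments can be read off from $\hat\rho_1$.
\end{proof}

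\section{Poles of the model series}\label{sec.poles}

\begin{proposition}\label{prop.pole}
If $\psi$ and $\psi'$ have the same series $\rho$, then
\[
\tau(k,n)\,\tau'(k,n-1)=\tau(k,n-1)\,\tau'(k,n)\qquad\text{for } n>k\ge1 .
\]
\end{proposition}

\begin{proof}
Let $\mathbf a_l$ and $\mathbf b_l$ be the columns of $A_LU_L$ and $B_L\tilde U_L$. By
Cramer's rule,
\begin{equation}\label{eq.P}
\Phi_n:=\det(B_L)\,\Theta_n^L=\sum_S\frac{\kappa_S}{\kappa_{[-L,n]}}\,\delta_S,
\end{equation}
where $\delta_S$ is the determinant whose $l$th column is $\mathbf a_l$ for $l\in S$ and
$\mathbf b_l$ for $l\notin S$. We expand in powers of $\eps$ and $\nu$ at the origin. Fix
$k$, let $h=k+\frac12$, and give $\eps^a\nu^b$ the weight $a+bh$. Write $v(\cdot)$ for
the least weight occurring in a series. We claim that for $k\le n<L$,
\begin{equation}\label{eq.initial}
\Phi_n=\gamma_k\,\tau(k,n)\,\eps^{k(k+1)/2}\nu^{-k}+(\text{terms of higher weight}),
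\end{equation}
where $\gamma_k\ne0$ depends only on $k$.

By \eqref{eq.ad}, $X^p=\ad_Z^{p-1}(N_\nu^{-1})[N,Z]/(p-1)!$ for $p\ge1$. So $X^p$ has at
most a simple pole at $\nu=0$, and its residue sends $g$ to
\[
\frac1{(p-1)!}\CT_\omega\Bigl[(\psi(w)-\psi(\omega))^{p-1}g(\omega)\,(N\psi)(\omega)\Bigr],
\]
where $\CT$ denotes the constant term. At $\nu=0$ the $l$th column of $U_L$ is the formal
series $\psi^l$ with the powers below $-L$ removed. For $p\le L$ the removal does not
affect the residue. Now $\CT[\psi^mN\psi]$ is $1$ for $m=-1$ and $0$ otherwise. Hence,
for $p\le L$, the coefficient of $\eps^p$ in $\mathbf a_l$ has no pole unless
$p\ge-l\ge1$. When $p=-l$, its residue is a nonzero universal multiple of (the truncation
of) $\psi^{*p}$. In the same way, the coefficient of $\eps^p$ in $\mathbf b_l$ has no
pole unless $p\ge l\ge1$. Terms with $p>L$ have positive weight. Thus
\[
v(\mathbf a_l)\ge-\alpha(l),\qquad v(\mathbf b_l)\ge-\alpha(-l),
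\]
where $\alpha(l)=(h+l)_+$ for $l<0$ and $\alpha(l)=0$ for $l\ge0$.

We also have $v(\kappa_l)=l-h\sgn l$. So the weight of the term $S$ in \eqref{eq.P} is at
least a constant independent of $S$ plus
\[
\sum_{l\in S}\bigl(v(\kappa_l)-\alpha(l)+\alpha(-l)\bigr)=\sum_{l\in S}\sgn(l)\,(|l|-h)_+ .
\]
The summand is nondecreasing in $l$. Since $n\ge k$, it increases strictly from $l=n$ to
$l=n+1$. Hence this lower bound is least for $S=[-L,n]$ and for no other set. Its value
there is $-\sum_{i=1}^k(h-i)$, the weight of the monomial in \eqref{eq.initial}.

For $S=[-L,n]$ the leading terms of the columns are as follows. For $-k\le l\le-1$ we
have a nonzero constant times $\eps^{|l|}\nu^{-1}\psi^{*|l|}$. For the other $l\le n$ we
have $\psi^l$, and for $l>n$ we have $(\psi^*)^{-l}$. The columns with $l<-k$ are $w^l$
plus lower powers, and those with $l>n$ are $w^l$ plus higher powers. The determinant
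therefore reduces to the matrix of coefficients of $w^{-k},\dots,w^n$ in
$\psi^{*k},\dots,\psi^*,1,\psi,\dots,\psi^n$. Column operations replace these functions
by $F_{-k},\dots,F_n$, and by \eqref{eq.faber} the resulting determinant is $\tau(k,n)$.
This proves \eqref{eq.initial}.

Now suppose that $\rho=\rho'$. On the circle $|\nu|=\frac12$, the coefficients of $B_L$
and $M$ are bounded in norm uniformly in $L$. So the coefficients of $\det B_L$ and
$\det M_{\Omega_-}$ grow at most polynomially in $L$, and by \eqref{eq.schur} so do those
of $\Phi_{n-1}$. Lemma \ref{lem.rho} then shows that
\[
\Phi_n\Phi_{n-1}'-\Phi_{n-1}\Phi_n'=\Phi_{n-1}\Phi'_{n-1}
\Bigl(\frac{\Theta_n^L}{\Theta_{n-1}^L}-\frac{\Theta_n'^L}{\Theta_{n-1}'^L}\Bigr)
=O(L^{-\infty})
\]
on this circle, at each order in $\eps$. The coefficients on the left have no pole inside
the circle other than $\nu=0$. By Cauchy's formula the coefficient of
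$\eps^{k(k+1)}\nu^{-2k}$ tends to zero as $L\to\infty$. By \eqref{eq.initial} it equals
$\gamma_k^2\bigl(\tau(k,n)\tau'(k,n-1)-\tau(k,n-1)\tau'(k,n)\bigr)$ for all $L>n$.
\end{proof}

\begin{corollary}\label{cor.tau}
Let $\psi$ come from an analytic obstacle of capacity one, and let $\psi'$ be any series
as in \S\ref{sec.model}. Suppose that $\hat\rho_p=\hat\rho_p'$ and $\tau(j,j)=\tau'(j,j)$
for all $p$ and $j$. Then the coefficients of $\psi'$ decrease exponentially, and
$\tau(k,n)=\tau'(k,n)$ for all $k$ and $n$.
\end{corollary}

\begin{proof}
The moments \eqref{eq.moments} agree. By monotone convergence,
\[
\sum_n n\cosh(an)|x'_{n+1}|^2=\sum_n n\cosh(an)|x_{n+1}|^2<\infty
\]
for small $a>0$. So $\rho_p$ and $\rho_p'$ lie in $\cR_{\exp}$, and $\rho=\rho'$ by Lemma
\ref{lem.borel}. Now apply Proposition \ref{prop.pole} inductively, starting from $n=k$,
and use the symmetry $\tau(k,n)=\tau(n,k)$.
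\end{proof}

Theorem \ref{thm.tau} follows from Theorem \ref{thm.shifts}, Lemma \ref{lem.diag},
Proposition \ref{prop.inv} and Corollary \ref{cor.tau}.

\section{Uniqueness for isopolar obstacles}\label{sec.unique}

\subsection{Recovery of the Riemann map}

By \eqref{eq.grunsky}, $b_{kn}$ equals $x_{k+n}$ plus a polynomial in
$x_2,\dots,x_{k+n-2}$. In particular,
\[
b_{1,m-1}=x_m,\qquad b_{2,m-2}=x_m+h_m,\qquad h_m:=\frac12\sum_{i=2}^{m-2}x_ix_{m-i}.
\]
Assume that no $\tau(k,n)$ vanishes. Split off the last row and column of
$C_{k\times n}$, and define $g_{kn}$ by
\[
C_{k\times n}=\begin{pmatrix}C_\circ&\mathbf u\\ \mathbf v&C_{kn}\end{pmatrix},\qquad
g_{kn}=C_{kn}+\mathbf v\,C_\circ^*(I-C_\circ C_\circ^*)^{-1}\mathbf u .
\]
In the block matrix defining $\tau(k,n)$, take the Schur complement of the submatrix
defining $\tau(k-1,n-1)$. This is a Hermitian $2\times2$ matrix with off-diagonal entry
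$g_{kn}$. Its diagonal entries and determinant are ratios of values of $\tau$, whence
\begin{equation}\label{eq.g}
|g_{kn}|^2=\frac{\tau(k,n-1)\tau(k-1,n)-\tau(k,n)\tau(k-1,n-1)}{\tau(k-1,n-1)^2}.
\end{equation}
Inverting this $2\times2$ matrix at the stage $(k-1,n-1)$ shows also that the lower right
entry of $C_\circ^*(I-C_\circ C_\circ^*)^{-1}$ is
$\bar g_{k-1,n-1}\,\tau(k-2,n-2)/\tau(k-1,n-1)$.

Let $\bbF_m$ be the field generated over the algebraic numbers by $x_i,\bar x_i$,
$i\le m$. Write
\[
g_{k,m-k}=\sqrt{k(m-k)}\,(x_m+q_{k,m}).
\]
Then $q_{1,m}=0$. For $k=2,3$, the number $x_{m-1}$ enters $q_{k,m}$ only through the
last entries of $\mathbf u$ and $\mathbf v$. So $q_{k,m}=Q_{k,m}(x_{m-1})$, where
$Q_{k,m}$ is a polynomial of degree at most two over $\bbF_{m-2}$. The formulas above
give
\begin{equation}\label{eq.Q}
\begin{split}
Q_{2,m}(y)&=\frac{(m-3)\,\bar x_{m-2}}{\tau(1,m-3)}\,y^2+(\cdots)\,y+h_m,\\
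Q_{3,m}(y)&=\frac{2(m-4)\,\tau(1,m-5)\,(\bar x_{m-2}+\bar q_{2,m-2})}{\tau(2,m-4)}\,y^2+\cdots .
\end{split}
\end{equation}

\begin{proposition}\label{prop.recover}
Let $(x_m)$ come from an obstacle as in Theorem \ref{thm.analytic}, and let $(x_m')$ be
any sequence with $\tau'(k,n)=\tau(k,n)$ for all $k,n$. Then there is a number $u$ of
modulus one such that either $x_m'=u^mx_m$ for all $m$, or $x_m'=u^m\bar x_m$ for all
$m$.
\end{proposition}

\begin{proof}
Call $y\in\bbC$ \textit{generic} over a field if $y$ and $\bar y$ are algebraically
independent over it. A polynomial relation in $y,\bar y$ with coefficients in that field
then holds identically. By hypothesis, $\operatorname{trdeg}\bbF_m-2m$ is bounded below.
It is nonincreasing, hence eventually constant. So $x_m$ is generic over $\bbF_{m-1}$ for
large $m$. In what follows $m$ is always large. In particular $h_m\ne0$, and
$q_{2,m}\neq0$ by \eqref{eq.Q}.

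\textit{Step 1: $Q_{3,m}/Q_{2,m}$ is not constant.} Otherwise, comparing leading and
constant coefficients gives
\begin{multline*}
2(m-4)\,\tau(1,m-5)\,\tau(1,m-3)\,(\bar x_{m-2}+\bar q_{2,m-2})\,h_m\\
=(m-3)\,\bar x_{m-2}\,\bigl[\tau(2,m-4)\,Q_{3,m}(0)\bigr].
\end{multline*}
Every factor here, including the bracket, is a polynomial in $x_{m-2},\bar x_{m-2}$ over
$\bbF_{m-3}$. We may therefore replace $\bar x_{m-2}$ by $0$ while keeping $x_{m-2}$.
This gives $\tau(1,m-5)\tau(1,m-4)\bar q_{2,m-2}h_m=0$, which is false. Since $x_{m-1}$
is generic over $\bbF_{m-2}$, it follows also that $q_{3,m}/q_{2,m}$ is not real.

\textit{Step 2: comparison at a single index.} Let $\bbK_m$ be the field generated by
$\bbF_m$ and $\bbF_m'$. By \eqref{eq.g} we have $|x_m|=|x_m'|$ and
\begin{equation}\label{eq.lin}
2\re(x_m\bar q_{k,m})+|q_{k,m}|^2=2\re(x_m'\bar q_{k,m}')+|q'_{k,m}|^2,\qquad k=2,3 .
\end{equation}
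By Step 1 these two equations can be solved in the form $x_m=\ell(x_m')$, where $\ell$ is
a real affine map of $\bbC$ with coefficients in $\bbK_{m-1}$. Thus
$\bbK_m=\bbK_{m-1}(x_m',\bar x_m')$. So $\operatorname{trdeg}\bbK_m-2m$ is eventually
nonincreasing. It is bounded below, hence eventually constant, and $x_m'$ is generic over
$\bbK_{m-1}$ for large $m$.

The relation $|\ell(y)|^2=|y|^2$ holds at $y=x_m'$, hence identically. So $\ell$ is a
linear isometry, and $x_m$ too is generic over $\bbK_{m-1}$. Put $\iota_m=\ell^{-1}$.
Reading \eqref{eq.lin} as an identity in $x_m$, we get
\[
x_m'=\iota_m(x_m),\qquad q'_{k,m}=\iota_m(q_{k,m}),\quad k=2,3 .
\]

\textit{Step 3: comparison of successive indices.} By Step 2,
$(Q_{3,m}'/Q_{2,m}')(\iota_{m-1}y)$ equals $(Q_{3,m}/Q_{2,m})(y)$ if $\iota_m$ is a
rotation, and equals its conjugate if $\iota_m$ is a reflection. This holds at
$y=x_{m-1}$, which is generic over $\bbK_{m-2}$, and so it holds identically. A
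nonconstant function cannot be both meromorphic and antimeromorphic. Hence $\iota_m$ and
$\iota_{m-1}$ are both rotations or both reflections. After conjugating the sequence $x'$
if necessary, we have $\iota_m(y)=u_my$ with $|u_m|=1$ for all large $m$.

In the same way, $|Q_{2,m}'(u_{m-1}y)|=|Q_{2,m}(y)|$ identically. The two polynomials are
therefore proportional, and evaluation at $x_{m-1}$ shows that their ratio is $u_m$.
Comparing coefficients in \eqref{eq.Q}, we find
\[
u_m=u_{m-1}^2/u_{m-2},\qquad h_m'=u_mh_m .
\]
The first equation gives $u_m=au^m$ for large $m$, with $|a|=|u|=1$. Replace $x_m'$ by
$u^{-m}x_m'$ for every $m$. Choose $m_1$ so that $a,u\in\bbK_{m_1-1}$, and so that for
$m\ge m_1$ we have $x_m'=ax_m$, $h_m'=ah_m$, and $x_m$ generic over $\bbK_{m-1}$. For
$m>2m_1$,
\[
0=h_m'-ah_m=a\sum_{2\le i<m_1}(x_i'-x_i)\,x_{m-i}+\frac{a^2-a}{2}\sum_{i=m_1}^{m-m_1}x_ix_{m-i}.
\]
The $x_i$ with $i\ge m_1$ are algebraically independent over $\bbK_{m_1-1}$. So $a=1$,
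and $x_i'=x_i$ for $i<m_1$ as well.
\end{proof}

The substitutions $x_m\mapsto u^mx_m$ and $x_m\mapsto\bar x_m$ correspond to a rotation
and a reflection of the obstacle, and $c_0$ corresponds to a translation. Thus Theorem
\ref{thm.analytic} follows from Theorem \ref{thm.tau} and Proposition
\ref{prop.recover}.

\subsection{Generic smooth obstacles}

\begin{proof}[Proof of Theorem \ref{thm.generic}]
For $\cO,\cO'\in\cX$, let $\operatorname{dist}(\cO,\cO')$ be the $\ell^2$ distance
between the orbits of $(x_m)$ and $(x_m')$ under rotations and reflections. For $r>0$,
let $\mathcal U_r$ be the interior of the set of $\cO\in\cX$ such that
$\operatorname{dist}(\cO,\cO')<r$ for every $\cO'$ isopolar to $\cO$. By Theorem
\ref{thm.shifts} and Lemma \ref{lem.diag}, each obstacle in $\bigcap_n\mathcal U_{1/n}$
is determined by its resonances. The obstacles of Theorem \ref{thm.analytic} are dense in
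$\cX$: one truncates \eqref{eq.psi} and adds a small, exponentially decreasing,
algebraically independent tail. It therefore suffices to show that each such $\cO$ lies
in $\mathcal U_r$.

If it does not, there are $\cO_i\to\cO$ and obstacles $\cO_i'$, isopolar to $\cO_i$, with
$\operatorname{dist}(\cO_i,\cO_i')\ge r$. Normalize all of them to have capacity one and
to contain $0$ in their interiors, keeping $\cO_i\to\cO$. The constant terms of the maps
$\psi_i'$ then have modulus at most $2$. The moments \eqref{eq.moments} of $\psi_i'$
equal those of $\psi_i$, so the $\psi_i'$ are bounded in every Sobolev space. A
subsequence converges in $C^\infty(S^1)$ to a series $\psi'$ as in \S\ref{sec.model}.

By Lemma \ref{lem.diag}, Proposition \ref{prop.inv} and continuity, $\psi$ and $\psi'$
have the same $\tau(j,j)$ and the same $\hat\rho_p$. Corollary \ref{cor.tau} and
Proposition \ref{prop.recover} show that $(x_m')$ lies in the orbit of $(x_m)$. This
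contradicts $\operatorname{dist}(\cO_i,\cO_i')\ge r$.
\end{proof}

\appendix

\section{Gram determinants of high order}\label{app.gram}

Here we prove Lemma \ref{lem.link}. Recall that $c=1$ and that $0$ is interior to $\cO$.
We treat $\eps$ as a real formal variable, and all estimates refer to a fixed order in
$\eps$.

Let $\mathcal A$ be the algebra of matrices $H$ on $\bbZ$ such that
$|H_{lm}|\le C_q\langle m\rangle^r\langle l-m\rangle^{-q}$ for some $r$ and all $q$. The
matrices decreasing rapidly in both indices form an ideal $\mathcal I$, and $\equiv$ will
denote equality modulo $\mathcal I$. The projection $\Pi$ onto $\{l>0\}$ is central in
$\mathcal A/\mathcal I$. Let $N^{-1}$ be the inverse of $N$ on $\{l\ne0\}$, extended by
zero, and use it in place of $N_\nu^{-1}$ to define $X_0,Y_0,A_0,B_0$. The identities
\eqref{eq.ad} then hold modulo $\mathcal I$.

Let $\partial^{-1}$ denote integration of polynomials from $0$. For $l\ge0$ put
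\[
f_l=\sum_{p\ge0}\frac{\eps^p\bar z^p}{p!}\,\partial^{-p}F_l(z),\qquad f_{-l}=\bar f_l .
\]
The same formula with $z^l$ in place of $F_l$ gives $e_l$. By \eqref{eq.faber}, it follows
that
\begin{equation}\label{eq.basis}
e_m=\sum_{l=0}^m(\text{coefficient of $w^l$ in }\psi^m)\,f_l,\qquad m\ge0 .
\end{equation}
Let $\mathcal E$ be the matrix whose columns are the $f_l\circ\psi$. Then
$H=\mathcal E^*V^{-1}\mathcal E$ is the matrix $G$ written in the basis $f_l$.

\begin{lemma}\label{lem.H}
The coefficients of $H$ lie in $\mathcal A$, and $H\Pi\equiv NB_0^{-1}A_0\Pi$.
\end{lemma}

\begin{proof}
Let $g_p=(\partial^{-p}F_l)\circ\psi$. We claim that $g_p=X_0^pw^l+O(l^{-\infty})$ in
$C^\infty(S^1)$. For $p=0$ this is \eqref{eq.faber}. Since $Ng_p=[N,Z]g_{p-1}$, induction
gives the claim up to an additive constant. For $p\ge1$ the polynomial $\partial^{-p}F_l$
vanishes at $0$, so $\oint g_p\,d\psi/\psi=0$. Also
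$\oint(X_0^pw^l)\,d\psi/\psi=O(l^{-\infty})$, because $X_0^p\in\mathcal A$. Hence the
constant is $O(l^{-\infty})$. Thus $\mathcal E\Pi\equiv A_0\Pi$. The columns with $l<0$
are obtained by conjugation, so $\mathcal E$ has coefficients in $\mathcal A$.

Up to a smooth kernel, the coefficient of $\eps^p$ in $V$ has kernel
$-|\psi(w)-\psi(\omega)|^{2p}\log|w-\omega|^2/p!^2$. Hence by \eqref{eq.ad},
\[
V\Pi\equiv\sum_{m}\frac{\eps^m}{m!^2}\ad_Z^m\ad_{Z^*}^m(N^{-1})\,\Pi
\equiv\sum_{p,q}\frac{\eps^{p+q}(-1)^q}{p!\,q!}Z^pY_0^{p+q}N^{-1}Z^q\,\Pi .
\]
Since $N^{-1}X_0^{*q}=(-Y_0)^qN^{-1}$, the last expression is $B_0N^{-1}A_0^*\Pi$. The
invertible operator $V(0)$ differs from $|N|^{-1}$ by a smoothing operator, so
$V(0)^{-1}\in\mathcal A$. Therefore
$H\Pi\equiv A_0^*(B_0N^{-1}A_0^*)^{-1}A_0\Pi\equiv NB_0^{-1}A_0\Pi$, the inverse being
taken modulo $\mathcal I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.link}]
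We work to relative order $\eps^P$. Fix $R\ge2P+3$, and put $\Omega=[-R,R]$,
$\Omega_0=\{|l|<j-R\}$ and $\Omega^\pm=\pm(j+\Omega)$. In \eqref{eq.CB} with $K=2j\pm1$,
only sets with $\Omega_0\subset S\subset\Omega_0\cup\Omega^+\cup\Omega^-$ contribute. For
these, $\det G_S$ is $\det G_{\Omega_0}$ times a principal minor of the Schur complement
$G^\sharp$ of $G_{\Omega_0}$, which is a matrix on $\Omega^+\cup\Omega^-$. Let $H^\sharp$
be the corresponding Schur complement for $H$.

By \S\ref{sec.asymp}, a diagonal rescaling turns $H|_{\eps=0}$ into $I+\mathcal C$, with
$\mathcal C\in\mathcal I$ and $\|\mathcal C\|<1$. Writing $\mathcal C_0$ for
$\mathcal C_{\Omega_0}$, we have
\[
(I+\mathcal C_0)^{-1}=I-\mathcal C_0+\mathcal C_0(I+\mathcal C_0)^{-1}\mathcal C_0 .
\]
So this inverse differs from $I$ by a family which is bounded in $\mathcal I$ as $j$
varies. Expanding $(H_{\Omega_0})^{-1}$ in powers of $\eps$ expresses each coefficient of
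$H^\sharp$ as a finite sum of words whose letters are bounded in $\mathcal A$. A word with
a letter bounded in $\mathcal I$ has entries $O(j^{-\infty})$ on
$\Omega^+\cup\Omega^-$. Hence, up to $O(j^{-\infty})$, the matrix $H^\sharp$ is block
diagonal, and by Lemma \ref{lem.H} its block on $\Omega^+$ may be computed from
$\Pi NB_0^{-1}A_0\Pi$.

Write the entries of this block as sums over paths. Those which move a distance $j/2$ or
more from $j$ contribute $O(j^{-\infty})$. After a shift by $j$, the others are exactly
the terms of $N_\nu M^\sharp$ in the proof of Lemma \ref{lem.rho}, with $L=\infty$ and
$\nu=j$. On these paths we may expand each $(j+a)^{-1}$ in powers of $1/j$. So the block
has the same expansion as $N_\nu M^\sharp$.

We return to the basis $e_l$ by the triangular substitution \eqref{eq.basis}, which acts
on this block by $U_\Omega$ with $\nu=j$. For integers $l,m$ we have
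\[
\CT\bigl[\psi^{*l}\,N(\psi^*)^{-m}\bigr]=-m\CT\bigl[(\psi^*)^{l-m-1}N\psi^*\bigr]=m\delta_{lm},
\]
which says that $U_\Omega^*N_j\tilde U_\Omega=N_j$ on $\Omega$. Thus the block of
$G^\sharp$ on $\Omega^+$ has the expansion of $N_\nu\tilde U_\Omega^{-1}M^\sharp U_\Omega$.
This block is Hermitian, and the block on $\Omega^-$ is its complex conjugate, so the two
have the same principal minors. The entries of $U_\Omega$ and the ratios of the weights
$d_{j+l}$ are rational in $j$, so all errors remain $O(j^{-\infty})$.

Now put
\[
\Sigma_n=\sum_{S\subset\Omega,\ |S|=R+n+1}\kappa_S
\det\bigl(\tilde U_\Omega^{-1}M^\sharp U_\Omega\bigr)_S .
\]
Using $(j+l)d_{j+l}=jd_j\kappa_l$ in \eqref{eq.CB}, and sorting the sets $S$ by the sizes
of $S\cap\Omega^\pm$, we obtain
\[
\frac{E_{2j+1}}{(jd_j)^2E_{2j-1}}\sim
\frac{\sum_{q}\Sigma_q\Sigma_{-q}}{\sum_{q}\Sigma_{q-1}\Sigma_{-q-1}},
\]
where only $|q|\le P$ matters. For the indices which occur, \eqref{eq.schur} and Lemma
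\ref{lem.rho} give $\Sigma_n/\Sigma_{n-1}=\kappa_n\rho(\nu+n)$ to relative order
$\eps^P$. So the numerator is $\Sigma_0^2\,\Xi(\nu)$, the denominator is
$\Sigma_{-1}^2\,\Xi(\nu-1)$, and $\Sigma_0/\Sigma_{-1}=\rho(\nu)$.
\end{proof}

\end{document}
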